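\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\langle\sigma\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up with prescribed sup norm]
{Blow-up with prescribed sup norm for supercritical heat equations in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which functions of time can be the sup norm of a positive solution of a Sobolev supercritical heat equation that blows up at a single point. We show that $e^{1/a(t)}$ occurs, up to a factor $1+o(1)$, for every smooth function $a$ that is positive before the blow-up time and vanishes at that time. In particular, the sup norm can oscillate arbitrarily strongly and can grow arbitrarily fast.

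This holds for $u_t=\Delta u+u^p$ with Neumann conditions, after an arbitrarily small smooth deformation of any bounded domain, for all $p>5$ when $n=3$ and for all but countably many supercritical $p$ when $n\ge4$. It also holds for $u_t=\Delta u+V(x)u^p$ with Dirichlet conditions, at any interior point and for every supercritical $p$, with $V$ smooth and arbitrarily close to $1$. Thus single-point type II blow-up occurs in autonomous problems throughout the range of exponents where it is impossible for radial solutions. The proof uses a moving spike, on which the fixed boundary or coefficient acts as a time-dependent control.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $n\ge3$ and $p>p_S:=(n+2)/(n-2)$, and ``smooth'' means $C^\infty$. In a smooth bounded domain $\Omega\subset\R^n$ we study positive classical solutions of the Neumann problem
\begin{equation}\label{N}
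u_t-\Delta u=u^p\ \hbox{ in }\Omega,\qquad \partial_\nu u=0\ \hbox{ on }\partial\Omega,\qquad u(\cdot,0)=u_0,
\end{equation}
and of the Dirichlet problem
\begin{equation}\label{D}
u_t-\Delta u=V(x)u^p\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\partial\Omega,\qquad u(\cdot,0)=u_0,
\end{equation}
where $u_0$ is bounded and $V$ is smooth and positive. We write $T$ for the maximal existence time and
$$U(t):=\|u(\cdot,t)\|_\infty.$$
If $T<\infty$, blow-up is of type I when $(T-t)^{1/(p-1)}U(t)$ is bounded, and of type II when it is not. We shall use the constants
\begin{gather*}
m=\frac2{p-1},\qquad h=\frac{n-2}2,\qquad \gamma=h-m>0,\qquad c_*=(m+2)(n-2-m),\\
\nu_l=\big((l+h)^2-c_*\big)^{1/2},\qquad l=0,1,2,\dots
\end{gather*}
One has $\nu_1=|\gamma-1|$, so that $\nu_l$ is real for $l\ge1$. The number $\nu_0$ is real exactly when $p\ge p_{JL}$, where $p_{JL}$ is the Joseph--Lundgren exponent, which is infinite for $n\le10$.

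\section{Prescribing the sup norm}
\subsection{Main results}
Quittner and Souplet \cite{QS26} asked whether $U$ must become monotone near the blow-up time. For every $p>p_S$ they constructed positive solutions in $\R^n$ whose sup norm oscillates and is arbitrarily large along a sequence of times. Those solutions consist of infinitely many separate peaks and blow up at space infinity. Bounded domains were left open. We take up the broader question:
\begin{equation}\label{Q}
\hbox{Which functions can occur as $U$, when $u$ blows up at a single point?}
\end{equation}

Call $M:\R\to(0,\infty]$ \emph{admissible} if
$$M(0)=\infty\quad\hbox{and}\quad M^{-\eps}\in C^\infty(\R)\ \hbox{ for every }\eps>0.$$
Examples are $\exp\big((2+\sin(1/t))/|t|\big)$, and $e^{1/a}$ for any smooth $a\ge0$ with $a(0)=0$. Call $p$ \emph{resonant} if
\begin{equation}\label{res}
(n-3)p=n+1,\quad\hbox{or}\quad (\nu_l-l)-(\nu_{l'}-l')\in2\mathbb Z\ \hbox{ for some } l\ne l'.
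\end{equation}
No exponent is resonant if $n=3$, only $p=5$ is if $n=4$, and at most countably many are if $n\ge5$; see Remark~\ref{remres}.

\begin{theorem}\label{thmN}
Let $p>p_S$ be nonresonant, $D\subset\R^n$ a smooth bounded domain and $x_0\in\partial D$. Let $M$ be admissible and finite on $(-\infty,0)$, and let $k_0\in\mathbb N$, $\eps_0>0$. There exist a smooth diffeomorphism $\Psi:\overline D\to\overline\Omega$, with
$$\Psi(x_0)=x_0,\qquad \|\Psi-{\rm id}\|_{C^{k_0}}<\eps_0,$$
and a positive $u_0\in C^\infty(\overline\Omega)$, such that the solution of \eqref{N} has $T<\infty$, blows up only at $x_0$, and satisfies
\begin{equation}\label{rate}
\lim_{t\to T}\frac{U(t)}{M(t-T)}=1.
\end{equation}
\end{theorem}

In particular, $\Omega$ can be strictly convex and as close to a ball as we wish. If we perturb the coefficient instead of the domain, no exponent has to be excluded, and blow-up can take place in the interior.

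\begin{theorem}\label{thmD}
Let $p>p_S$, let $\Omega$ be any smooth bounded domain and $x_0\in\Omega$, and let $M,k_0,\eps_0$ be as above. There exist $V$, with $V-1\in C_c^\infty(\Omega)$ and $\|V-1\|_{C^{k_0}}<\eps_0$, and a positive $u_0\in C^\infty(\overline\Omega)$, such that the solution of \eqref{D} has $T<\infty$, blows up only at $x_0$, and satisfies \eqref{rate}.
\end{theorem}

Both phenomena of \cite{QS26} can therefore be produced by a single spike in a bounded domain.

\begin{corollary}\label{cor}
In the setting of either theorem, each of the following occurs for suitable $\Psi$ (or $V$) and $u_0$.

(i) $U(t)\ge\Phi\big(1/(T-t)\big)$ for all $t$ close to $T$, where $\Phi$ is any given increasing function.

(ii) $U(T+t_{2k})<N_k$ and $U(T+t_{2k-1})>M_k$ for all large $k$. Here $t_k\nearrow0$ and $N_k$ are fixed explicit sequences, and $M_k$ is any given sequence.
\end{corollary}

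Let us compare this with what is known on type II blow-up of positive solutions of $u_t-\Delta u=u^p$, in $\R^n$ or under Dirichlet conditions. For $p_S<p<p_{JL}$, radial solutions are of type I, by Matano and Merle \cite{MM} and Mizoguchi \cite{Mi}. Type II blow-up at finite points has been constructed for $p\ge p_{JL}$ \cite{HV,Se,Co,CMR}, for $n\ge7$ and $p=(n+1)/(n-3)$ \cite{DMW}, and for $n\ge5$ and $p=3$ \cite{DMWZ}. The rates in these works are at most polynomial. Below $p_{JL}$, the constructions need $p$ to be the Sobolev exponent of a lower dimension. We know of no earlier example in a bounded domain for a supercritical power in dimension three.

\subsection{Discussion and remarks}

\begin{remark}\label{remprof}
{\bf (Profile and continuation)} Let $Q$ be the positive radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$. Near $x_0$, our solutions are close to $\la^{-m}Q((x-\xi(t))/\la)$, where $\la=M(t-T)^{-1/m}$ and $\xi$ moves with unit speed.

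The construction works on a two-sided neighborhood of $T$. It gives a weak continuation of $u$ which is singular exactly at the points $(\xi(t),t)$ with $M(t-T)=\infty$. Every closed set is the zero set of a smooth function. Hence the continuation can be singular on a Cantor set of times, or can carry a moving singularity during a time interval. We do not claim that it is the minimal continuation.
\end{remark}

\begin{remark}\label{remres}
{\bf (Resonances)} For $l\ne l'$, the difference $\nu_l-\nu_{l'}$ is strictly monotone in $c_*$ as long as both numbers are real, and $c_*$ is quadratic in $m$. So \eqref{res} holds for at most countably many $p$. If $n\le4$, then $\nu_0$ is not real, and the numbers $l+h-\nu_l$, $l\ge1$, are distinct and lie in $(0,n-2-m]\subset(0,2)$. The second alternative in \eqref{res} is then impossible. Nonresonance is used only in Lemma~\ref{control}.
\end{remark}

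\begin{remark}
{\bf (What is not proved)} The domain in Theorem~\ref{thmN} and the coefficient in Theorem~\ref{thmD} depend on $M$, and the method does not make them analytic. We do not settle problem \eqref{D} with $V\equiv1$, which is the exact setting of the open question in \cite{QS26}. Also, admissible functions grow faster than any power, so polynomial rates in \eqref{Q} are not covered.
\end{remark}

\begin{remark}
{\bf (Related methods)} Smooth nonanalytic data have been used to produce nonconvergent trajectories by Pol\'a\v cik and Rybakowski \cite{PR}, and to prescribe singular sets by Simon \cite{Si} for minimal hypersurfaces and by Tsiamis \cite{Ts} for mean curvature flow. Expansions around a moving singularity go back to Sato and Yanagida \cite{SY}. The splitting into an inner and an outer problem follows the parabolic gluing method; see \cite{CDM,DMW}. In that method the scale and the position of the spike are unknowns. Here both are prescribed, and we solve for the boundary.
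\end{remark}

\subsection{Sketch of proof of Theorem~\ref{thmN}}
We let a spike of width $\la(t)$ travel along $\partial D$ in the direction $z_1$, and we displace the boundary by an unknown function $g$.

$\bullet$ In the frame of the spike, a boundary mode $e^{i\sigma z_1}$ is a forcing of time frequency $\sigma$. By choosing its transversal profile we can cancel any finite number of terms in the expansion of the linear response at the center. This gives an \emph{outer} solver, whose solutions vanish at the center to a high order $J$. It accepts sources with little time regularity, provided they vanish to order about $2J$.

$\bullet$ The outer solver ignores the core of the spike, and leaves there an error of size about $\la^{(1-\kappa)J}$, with $\kappa$ small. Although $Q$ has infinite Morse index for $p<p_{JL}$, the linearized equation can be solved in the ball of radius $\rho=\la^{1/2-\kappa}$ with a polynomial loss, because no initial or lateral condition is imposed. This is the \emph{inner} solver.

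$\bullet$ Since $\la^{(1-\kappa)J}\ll\rho^{2J}$, the error made by cutting off the inner solution is acceptable for the outer solver. For large $J$ this gain beats all losses, and we get a contraction. The same map improves time regularity, which makes $g$ smooth.

\smallskip
Section~\ref{S3} constructs an approximate solution. Sections~\ref{S4} and~\ref{S5} treat the outer and inner problems. Theorem~\ref{thmN} is proved in Section~\ref{S6}, and the other results in Section~\ref{S7}.

\section{The moving frame and the approximate solution}\label{S3}

\subsection{Notation}
We move the blow-up time to $t=0$, let $M$ be any admissible function, and set $\la=M^{-1/m}$. Since every $\la^\eps$ is smooth and vanishes at $0$, we have, for $|t|\le1$, $k\ge1$ and $\eps>0$,
\begin{equation}\label{slow}
\la(t)\le C_k|t|^k,\qquad |\partial_t^k\log\la|\le C_{k,\eps}\la^{-\eps}\quad\hbox{where }\la>0.
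\end{equation}
An estimate containing $\eps$ is meant to hold for every $\eps>0$, with a constant depending on $\eps$. We fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Cut-offs such as $\chi(r/\la^a)$ are taken to be zero when $\la=0$.

A \emph{source} is a pair $q=(f,F)$ of a function and a vector field. It acts by
$$\langle q,\varphi\rangle=\int(f\varphi-F\cdot\nabla\varphi)$$
on test functions which need not vanish on the boundary. We identify $f$ with $(f,0)$ and $\dv(A\nabla w)$ with $(0,A\nabla w)$. Equations are understood as equalities of functionals, so they include the Neumann condition. Sources are multiplied by functions componentwise. If $Pw=(f,F)$ for one of the second order operators below and $\zeta$ is a spatial cut-off, then $P(\zeta w)=\zeta(f,F)$ plus a \emph{commutator}, whose two components are $O(|\nabla\zeta|(|F|+|\nabla w|+|w|))$ and $O(|\nabla\zeta||w|)$.

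\subsection{The moving frame}
Near $x_0$ we use coordinates $z=(z',z_n)$. Here $z_n$ is the signed distance to $\partial D$, positive in $D$, and $z'=(z_1,z'')$ are Fermi coordinates on $\partial D$ along a geodesic through $x_0=0$. The Euclidean metric is then the identity on the $z_1$-axis. Let $X$ be a smooth vector field on $\overline D$ which equals $\partial_{z_1}$ near $0$, and which is tangential and independent of $z_n$ in a collar of $\partial D$. Let $\Theta_t$ be its flow. For a small function $g(z')$ and a fixed cut-off $\vartheta$, equal to $1$ near $0$ and of small support, set
$$\Psi_g(z)=\big(z',\,z_n+\vartheta(z)g(z')\big),\qquad w(y,t)=u\big(\Psi_g(\Theta_t(y)),t\big).$$

From now on $\nabla$, $\dv$, $\Delta$ and integrals refer to a fixed auxiliary metric on $\overline D$, which is $dy^2$ in the chart. We let $r\le1$ be smooth and positive on $\overline D\setminus\{0\}$, with $r=|y|$ in the chart. Problem \eqref{N} in $\Omega=\Psi_g(D)$ becomes
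\begin{equation}\label{Ng}
\cN_g(w):=w_t-\dv(A_g\nabla w)-B_g\cdot\nabla w-w^p=0,
\end{equation}
where $\dv(A_g\nabla)+B_g\cdot\nabla$ is $X\cdot\nabla$ plus the Laplacian of the pulled-back metric.

For $g=0$ we drop the subscript and put $\mathcal A=\dv(A\nabla)+B\cdot\nabla$. Then $A(0,t)=I$, and the boundary condition is $\partial_nw=0$. The Euclidean metric and its volume density are polynomial in $z_n$, and the Jacobian of $\Psi_g$ does not involve $\nabla g$. Hence $A_g$ and $B_g$ are rational functions of $(g,\nabla g)$, evaluated at $y'+te_1$, with coefficients smooth in $(y,t)$. Moreover
\begin{equation}\label{Ag}
A_g-A=-(e_n\otimes\nabla g+\nabla g\otimes e_n)+O\big(r|\nabla g|+|g|+|\nabla g|^2\big).
\end{equation}

\subsection{The linearization at a steady state}
Set
$$Q_\la=\la^{-m}Q(r/\la),\qquad Q_0=Lr^{-m},\qquad H_\la=\Delta+pQ_\la^{p-1},\qquad\varrho=(r^2+\la^2)^{1/2},$$
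where $L^{p-1}=m(n-2-m)$. Thus $H_0=\Delta+c_*r^{-2}$. It is known that $Q'<0$, that $r^mQ\to L$ as $r\to\infty$, and that $Q<Q_0$ if $p\ge p_{JL}$; see \cite{JL,GNW} and \cite[Section~9]{QS}. As a function of $\log r$, $Y=r^mQ$ solves $Y''+2\gamma Y'-L^{p-1}Y+Y^p=0$, for which $L$ is a hyperbolic sink. So there is $\delta>0$ such that, for all $\beta$ and $k$,
\begin{equation}\label{Qas}
|(r\nabla)^\beta(\la\partial_\la)^k(Q_\la-Q_0)|\lesssim r^{-m}(\la/r)^\delta,\qquad r\ge\la.
\end{equation}
Also $Q_\la\approx\varrho^{-m}$. On the half-space $\R^n_+$ define
$$|w|_{k,b}=\sum_{|\beta|\le k}\|\varrho^{|\beta|-b}\nabla^\beta w\|_2,\qquad |(f,F)|_{k,b}=|f|_{k,b-2}+|F|_{k,b-1}.$$

\begin{lemma}\label{S}
Assume $b>2-\min(\gamma,1)$ and $b-1\ne\re\nu_l$ for all $l$. There are linear maps $S_\la$, depending smoothly on $\la>0$, such that $H_\la S_\la q=q$ in $\R^n_+$ and
$$|(\la\partial_\la)^iS_\la q|_{k+1,b}\le C_{i,k}|q|_{k,b},\qquad i,k\ge0.$$
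\end{lemma}

\begin{proof}
First let $\la=1$ and $k=0$. For large $C$, the operator $-\Delta+C\varrho^{-2}$ is coercive in the weighted space. Solving with it reduces the problem to $F=0$, and we may then reflect evenly. Since $pQ^{p-1}=c_*r^{-2}+o(r^{-2})$ and $|b-1|\ne\re\nu_l$, the operator $H_1$ is Fredholm from $|\cdot|_{2,b}$ to $|\cdot|_{0,b-2}$ \cite{LM}. Its cokernel consists of the solutions of $H_1\psi=0$ with $\varrho^{b-2}\psi\in L^2$.

Let $\psi_l(r)$ be a nonzero spherical harmonic coefficient of degree $l$ of such a solution, positive for small $r>0$. Let $Z=-Q'$ if $l\ge1$, and $Z=r^{-h+\nu_0}$ if $l=0$ and $p\ge p_{JL}$. The Wronskian $r^{n-1}(\psi_l'Z-\psi_lZ')$ vanishes at $0$, and its derivative is, respectively,
$$\big(l(l+n-2)-(n-1)\big)r^{n-3}\psi_lZ\qquad\hbox{or}\qquad p(Q_0^{p-1}-Q^{p-1})r^{n-1}\psi_lZ.$$
So $\psi_l/Z$ is nondecreasing, and at infinity $\psi_l\gtrsim r^{-m-1}=r^{\gamma-n/2}$ or $\psi_l\gtrsim r^{1-n/2}$. If $l=0$ and $p<p_{JL}$, then by \eqref{Qas} $r^h\psi_0$ is asymptotic to a nonzero sinusoid in $\log r$. In every case this contradicts $\varrho^{b-2}\psi\in L^2$. Thus $H_1$ has a bounded right inverse, and scaling gives uniformly bounded right inverses $\tilde S_\la$ of $H_\la$.

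If $\la/\la_0$ is close to $1$, then $\tilde S_{\la_0}\big(I+(H_\la-H_{\la_0})\tilde S_{\la_0}\big)^{-1}$ is a right inverse of $H_\la$, smooth in $\la$. We patch these by a uniform partition of unity in $\log\la$. The bounds for $k\ge1$ follow from local elliptic estimates, applied to the equation and its $\la$-derivatives.
\end{proof}

We fix $\kappa>0$ such that the lemma applies with $b=2-8\kappa$; in particular $\kappa<1/8$. We may assume $\delta\le\kappa/2$.

\subsection{The approximate solution}

\begin{lemma}\label{app}
For every $N$ there are $t_0>0$ and a function $w_a\approx\varrho^{-m}$ on $\overline D\times[-t_0,t_0]$, smooth where $\varrho>0$, with $\partial_nw_a=0$ on $\partial D$, such that $E_0:=\cN(w_a)$ and $w_a$ satisfy
\begin{align}
|(\varrho\nabla)^\beta\partial_t^k(w_a-Q_{\la(t)})|&\le C_{\beta,k}\,\varrho^{1-\kappa-m}&&\hbox{for all }\beta,k,\label{wa}\\
|\nabla^\beta\partial_t^kE_0|&\le C_k\,\varrho^N|t|^{(N-k)_+}&&\hbox{for }|\beta|\le N\hbox{ and all }k.\label{E0}
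\end{align}
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it A moving singularity.} Consider terms $r^{j-m}(\log r)^i\Phi(y/r,t)$ with $j\ge1$ and $\Phi$ smooth. By the Fredholm alternative on the hemisphere, $r^{-2}$ times such a term is the image under $H_0$ of a finite sum of such terms, with the same $j$ and with $\partial_n\Phi=0$ on the equator. Since $A(0,t)=I$, we can start from $Q_0$ and remove the error order by order in $j$. We sum the series by Borel's method with radial cut-offs, and join the result to a positive constant away from $0$. This gives $w_0\approx r^{-m}$, satisfying the Neumann condition and
\begin{equation}\label{w0}
|(r\nabla)^\beta\partial_t^k(w_0-Q_0)|\lesssim r^{1-m-\eps},
\end{equation}
such that $\cN(w_0)$ is smooth and vanishes to infinite order on $\{y=0\}$.

We make finitely many further corrections, all flat on $\{y=0\}$. If the error is $y_n^kf(y',t)+O(y_n^{k+1})$ at $\partial D$, we add $y_n^{k+2}f/((k+1)(k+2))$, cut off in a thin collar. In this way the error comes to vanish to any given order on $\partial D$. Next, if the error is $t^kf(y)+O(t^{k+1})$, we subtract $t^{k+1}f/(k+1)$. This preserves the Neumann condition and lowers the order of vanishing on $\partial D$ by at most two. We may thus assume that $\cN(w_0)$ also vanishes to order $2N$ on $\{t=0\}$, so that it satisfies \eqref{E0}.

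\smallskip
{\bf Step 2.} {\it The core.} Let $\la=\la(t)>0$ and $\rho=\la^{\eps_1}$, with $\eps_1>0$ small. Set
$$\bar w=Q_\la+(1-\chi(r/\la))(w_0-Q_0).$$
By \eqref{slow}, \eqref{Qas} and \eqref{w0},
$$|(\varrho\nabla)^\beta\partial_t^k\cN(\bar w)|\lesssim\la^{\delta-\eps}\varrho^{-m-1-\delta},\qquad r\le2\rho.$$
For $r\le2\la$ this is immediate. For $r\ge2\la$, put $Z=Q_\la-Q_0$ and use
$$\cN(\bar w)=\cN(w_0)+Z_t-(\mathcal A-\Delta)Z-\big[(w_0+Z)^p-w_0^p-(Q_0+Z)^p+Q_0^p\big].$$
Apply Lemma~\ref{S} with some $b$ such that $1-m-2\delta<b-n/2<1-m-\delta$. Define $W_0=0$ and $W_{i+1}=S_\la\mathcal F(W_i)$, where
$$\mathcal F(W)=\chi(r/\rho)\big[\cN(\bar w+W)+H_\la W\big]$$
is regarded as a function. In $\mathcal F(W_i)-\mathcal F(W_{i-1})$, the terms coming from $\partial_t$, from $\mathcal A-\Delta$ and from the nonlinearity gain, in the weighted norms, the factors $\rho^2$, $\rho$ and $\rho^{1/2}$. By induction on $i$, for all $k$ and $k'$,
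$$|\partial_t^k(W_{i+1}-W_i)|_{k',b}\lesssim\la^{\delta-\eps}\rho^{i/2}.$$
In particular $|(\varrho\nabla)^\beta\partial_t^kW_i|\lesssim\la^{\delta/2}\varrho^{1-m-2\delta}$ for $r\le2\rho$. Put
$$w_a=w_0+\chi(2r/\rho)(\bar w+W_i-w_0),$$
with $w_a=w_0$ when $\la=0$.

For $\rho/2\le r\le\rho$ and $|\beta|\le N$, we have $|\nabla^\beta\partial_t^k(E_0-\cN(w_0))|\lesssim\la^{\delta/2}\rho^{-m-3-N}$. This is $O(\rho^{2N})$ if $\eps_1$ is small. For $r\le\rho/2$ we have $E_0=\mathcal F(W_i)-\mathcal F(W_{i-1})$, and the same derivatives are $O(\la^{2N})$ if $i$ is large. Since $\la\le\rho\lesssim|t|$, this proves \eqref{E0}. Estimate \eqref{wa} follows from \eqref{w0}, the bound on $W_i$ and, for $r\ge\rho/2$, from \eqref{Qas}.
\end{proof}

\section{The outer problem}\label{S4}

\subsection{Parameters and norms}
Set $s=n+1$ and $c=\min(\kappa\delta/6,\,m/4)$. The symbol $C_0$ denotes exponents which depend only on $n$ and $p$. We shall choose a large integer $J\ge k_0$. We then take $N=2J+2s+2$, and $0<\eta<\min(m/4,1/2)$ such that
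\begin{equation}\label{eta}
\re\nu_l\notin(0,2\eta]\cup\{J+s-\eta\}\quad\hbox{for all }l.
\end{equation}
Finally we take $\Lambda$ large. Constants may depend on $J$, and on the index $K$ when it appears, but not on $\Lambda$, $\sigma$ or $j$.

Let $\tau=1/(8\Lambda)$ and $\chi_\Lambda(t)=\chi(t/\tau)$. Let $\theta_j(t)=\theta(\log\la(t)+j)$ be a smooth partition of unity on $\{\la>0\}$, with $\supp\theta\subset(-1,1)$. Put
$$\la_j=e^{-j},\qquad\rho_j=\la_j^{1/2-\kappa},\qquad\Sigma_j=\rho_j^{-2}.$$
We only consider those $j$ for which $\chi_\Lambda\theta_j\not\equiv0$. For them $\Lambda\lesssim\la_j^{-\eps}$, by \eqref{slow}.

We work with functions $f=\sum_{\sigma\in\Lambda\mathbb Z}f_\sigma(y)e^{i\sigma t}$ of period $2\pi/\Lambda$ in time. Functions supported in $|t|<\pi/\Lambda$ are extended periodically. Let $\sg=\Lambda+|\sigma|$, $\mu=r^{-1}+\sg$ and, for real $K\ge0$,
$$\omega_{\sigma,K}=r^\eta\mu^s\Big(\frac{\mu}{1+r^2\sg}\Big)^J\Big(\frac{\sg}{1+r^2\sg}\Big)^K.$$
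The outer and inner norms are
\begin{align*}
\|f\|_K^2&=\sum_\sigma\sum_{|\beta|\le s}\int_D\big|\omega_{\sigma,K}\,\mu^{-|\beta|}\nabla^\beta f_\sigma\big|^2,\\
[f]_{j,K}^2&=\sum_\sigma\sum_{|\beta|\le s}\int_D\big|\min(\sg,\Sigma_j)^K\sg^{s-|\beta|}\nabla^\beta f_\sigma\big|^2.
\end{align*}
With $d=(r^{-1}+\Lambda^{1/2})^{-1}$, the norms of a source are $\|(f,F)\|_K=\|d\,f\|_K+\|F\|_K$ and $[(f,F)]_{j,K}=[f]_{j,K}+[F]_{j,K}$. The index $K$ measures extra time regularity and serves only to prove that $g$ is smooth.

A \emph{multiplier of order $a$} is a function $\mathfrak m$ such that $|(r\nabla)^\beta\partial_t^k\mathfrak m|\le C_{\beta,k}\Lambda^kr^a$ for all $\beta,k$.

\begin{lemma}\label{norms}
(i) If $\mathfrak m$ has order $a\ge0$, then $\|\mathfrak mf\|_{K+a/2}\lesssim\|f\|_K$.

(ii) We have $|f|\lesssim r^J\|f\|_0$ and, for $k\ge2$, with $C$ independent of $K$,
$$\|r^{-J}f_1\cdots f_k\|_K\le C_Kk^{C_K}C^k\sum_i\|f_i\|_K\prod_{i'\ne i}\|f_{i'}\|_0.$$
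The same inequalities, without the powers of $r$, hold for $[\,\cdot\,]_{j,K}$.

(iii) If $f$ is supported in $\{r\le\rho\}$, where $\rho\lesssim\rho_j$, and $0\le a\le J-1$, then $[f]_{j,K}\lesssim\rho^{J-a-1}\|r^af\|_K$.

(iv) If $f$ is supported in $\{r\gtrsim\rho_j\}$, then $\|f\|_{K+1}\lesssim\Sigma_j^{J+s+1}[f]_{j,K}$.
\end{lemma}

\begin{proof}
The factor $\mu$ and the two quotients in $\omega_{\sigma,K}$ are nondecreasing in $\sg$, and each grows at most by a factor $k$ when $\sg$ is multiplied by $k\ge1$. The first quotient lies between $r^{-1}$ and $r^{-2}$. The second is comparable to $\min(\sg,r^{-2})$. These bounds give (iii) and (iv). The Fourier coefficients of $r^{-a}\mathfrak m$ decay rapidly in $\sigma/\Lambda$, so (i) follows from Young's inequality.

For (ii), restrict the functions to a dyadic shell $r\approx\bar r$, extend them to $\R^n$, and take the Fourier transform in $y$. The norm becomes an $L^2$ norm in $(\sigma,\xi)$ with weight
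$$\bar r^{\,\eta-s-J}(1+\bar r\sg+\bar r|\xi|)^s\,\mathfrak w_K(\sigma),$$
where $\mathfrak w_0\ge1$. At a sum of $k$ frequencies, each of the last two factors is at most $k^{C_K}$ times its value at one of the summands. By the Cauchy--Schwarz inequality, the $L^1$ norm of $\mathfrak w_K\hat f$ is at most $C\bar r^{\,J+s-\eta-(n+1)/2}\le C\bar r^J$ times the weighted $L^2$ norm. We conclude by Young's inequality and summation over the shells. For the inner norms the argument is the same, without shells.
\end{proof}

By (ii), a convergent power series in functions which are small for $K=0$ also converges in every $K$-norm in which these functions are finite.

\subsection{The boundary as a control}
By \eqref{Ag}, the main effect of $g$ in \eqref{Ng} is the source
$$\cB^0g=\big(0,\ e_n(\nabla g\cdot\nabla Q_0)+\nabla g\,\partial_nQ_0\big).$$
We use the following standard consequence of separation of variables and the Fourier transform in $\log r$; see \cite{Ko}.

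\smallskip\noindent
(K) {\it If $|a|\ne\re\nu_l$ for all $l$, then $H_0$ is an isomorphism from $\{v:r^a(|\nabla v|+|v|/r)\in L^2(\R^n_+)\}$ onto the functionals given by sources with $r^a(r|f|+|F|)\in L^2$. Suppose a source satisfies this condition for two such exponents $a_1<a_2$. Then the two solutions coincide if the source annihilates all separated Neumann solutions of $H_0\psi=0$ whose degree has real part in $(a_1-h,a_2-h)$.}

\smallskip\noindent
The separated solutions are $r^{-h\pm\nu_l}Y_l$, together with $r^{-h}\log r\,Y_l$ if $\nu_l=0$, where $Y_l$ is a spherical harmonic of degree $l$ which is even in $y_n$. In this section, test functions vanish near $y=0$.

\begin{lemma}\label{control}
Let $p$ be nonresonant and $\varpi=\max(r^{\eta-J-s},r^{2\eta})$. There are a finite-dimensional space $\mathcal V\subset C_c^\infty(\R^{n-2}\setminus\{0\};\mathbb C)$ and a linear map $q=(f,F)\mapsto(v,\phi)$, with $\phi\in\mathcal V$, such that
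$$-H_0v+\cB^0\big(e^{iy_1}\phi(y'')\big)=q\quad\hbox{in }\R^n_+,$$
$$\|\varpi(|\nabla v|+|v|/r)\|_{L^2}+|\phi|\lesssim\|\varpi(r|f|+|F|)\|_{L^2}.$$
\end{lemma}

\begin{proof}
Let $g=e^{iy_1}\phi(y'')$. The source $\cB^0g$ vanishes near $0$, is $O(r^{-m-1})$, and is supported where $|y''|\lesssim1$. It has finite norm because $2\eta<m$. Let $\mathcal K$ be the finite-dimensional space spanned by the separated solutions whose degree has real part in $(\eta-J-s-h,-h]$. By (K) and \eqref{eta}, it suffices to show that no nonzero $\psi\in\mathcal K$ is annihilated by all the sources $\cB^0g$.

The interior divergence of the vector field in $\cB^0g$ is $H_0(g\,\partial_nQ_0)$. Green's formula gives
\begin{align*}
\langle\cB^0g,\psi\rangle&=\int_{y_n=0}\psi\,(\nabla g\cdot\nabla Q_0-g\,\partial_n^2Q_0)
=\int_{y_n=0}g\,(\psi Q_0^p-\nabla\psi\cdot\nabla Q_0)\\
&=mL\int_{y_n=0}g\,k_\psi,\qquad\hbox{where } k_\psi=r^{-m-2}\big(r\partial_r+n-2-m\big)\psi .
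\end{align*}
The operator in parentheses is injective on $\mathcal K$ unless $\nu_l=\gamma$ for some $l$. That equality means $l(l+n-2)=2(n-2-m)$, which forces $l=1$ and $(n-3)p=n+1$. A harmonic polynomial which is even in $y_n$ is determined by its trace on $\{y_n=0\}$. So, for $\psi\ne0$, the trace of $k_\psi$ is a nontrivial sum of terms
$$r^{-a}P(y')(\log r)^\iota,\qquad a=m+2+h+l\pm\nu_l,\qquad\iota\in\{0,1\},$$
with $P$ a homogeneous polynomial of degree $l$, and one term for each $(l,a,\iota)$. The minus sign occurs only for nonreal $\nu_0$. Since $c_*\le n^2/4$, we have $\re\nu_l\ge l-1$, hence $\re a>2l$.

Choose a unit vector $\mathbf e\in\R^{n-2}$ such that some $P(\cdot,\mathbf e)$ is not identically zero. For each such term, let $k\le l$ be the order of vanishing of $P(x,\mathbf e)$ at $x=i$. At $y''=\xi\mathbf e$, as $\xi\to\infty$,
\begin{equation}\label{asy}
\int_\R e^{iy_1}r^{-a}P\,dy_1=\xi^{1+l-a}\int_\R\frac{e^{i\xi x}P(x,\mathbf e)}{(1+x^2)^{a/2}}\,dx\sim\frac{C\,e^{-\xi}\,\xi^{\,l-a/2-k}}{\Gamma(a/2-k)}
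\end{equation}
with $C\ne0$. This is Watson's lemma for a loop around $[i,i\infty)$. The coefficient is nonzero since $\re a>2k$. For $\iota=1$, differentiation in $a$ gives an extra factor $\frac12\log\xi$.

Up to a common constant, the exponent in \eqref{asy} is $(l\mp\nu_l)/2-k$. By nonresonance, different terms have different exponents or different powers of $\log\xi$. Hence $\int e^{iy_1}k_\psi\,dy_1$ does not vanish identically on $\{y''\ne0\}$, and $\langle\cB^0g,\psi\rangle\ne0$ for some $\phi$.
\end{proof}

\subsection{The outer solver}
Let $\chi_0$ be a cut-off supported in the chart and equal to $1$ near $\supp\vartheta$. Set
$$A^0=A(\cdot,0),\qquad P_0=\partial_t-\dv(A^0\nabla)-c_*r^{-2},\qquad\cB g=\chi_0\cB^0g,$$
where $g$ is evaluated at $y'+te_1$. A function is \emph{antiperiodic} if all its frequencies are odd multiples of $\Lambda$.

\begin{proposition}\label{outer}
For large $\Lambda$ there is a linear map $q\mapsto(v,g)$, defined on real antiperiodic sources, such that $P_0v+\cB g=q$. The function $g=g(z')$ is real, independent of time and zero on $\{z''=0\}$. For all $K\ge0$ and all integers $0\le k\le J+K$,
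$$\|v/d\|_K+\|\nabla v\|_K+\Lambda^c\big\|r^{c-m-1}\chi_0(\nabla g,\,g/r)\big\|_K+\|g\|_{C^k}\lesssim\|q\|_K.$$
\end{proposition}

\begin{proof}
Fix a frequency $\sigma\ge\Lambda$; negative ones are treated by conjugation. Let $P_\sigma=i\sigma-\dv(A^0\nabla)-c_*r^{-2}$. For a weight $\varpi$ put
$$\|v\|_{X(\varpi)}=\big\|\varpi\big(|\nabla v|+(r^{-1}+\sqrt\sigma)|v|\big)\big\|_{L^2},\qquad
\|q\|_{Y(\varpi)}=\Big\|\varpi\Big(|F|+\frac{|f|}{r^{-1}+\sqrt\sigma}\Big)\Big\|_{L^2}.$$
As a space of functionals, $Y(\varpi)$ is the dual of $X(1/\varpi)$. Let $\omega$ be $\omega_{\sigma,K}$ divided by its value at $r=\sigma^{-1/2}$.

\smallskip
{\bf Step 1.} {\it The region $r\ge1/\sigma$.} Let $\varpi_0=\min(1,\sqrt\sigma r)^\eta$. For a test function $\varphi$, put $\mathsf X=\|\varphi\|_{X(1/\varpi_0)}$ and $\mathsf Y=\|P_\sigma\varphi\|_{Y(1/\varpi_0)}$. Testing with $\bar\varphi$ and taking imaginary and real parts, we get
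$$\sigma\|\varphi\|_{L^2}^2\lesssim\mathsf X\mathsf Y,\qquad\|\nabla\varphi\|_{L^2}^2\lesssim\|\varphi/r\|_{L^2}^2+\mathsf X\mathsf Y.$$
Property (K) with $a=-\eta$, together with $A^0=I+O(r)$, gives
$$\|\chi(\sqrt\sigma r)\varphi\|_{X(1/\varpi_0)}\lesssim\mathsf Y+\sqrt\sigma\|\varphi\|_{L^2}+\sigma^{-1/2}\mathsf X.$$
Hence $\mathsf X\lesssim\mathsf Y+(\mathsf X\mathsf Y)^{1/2}+\sigma^{-1/2}\mathsf X$, and so $\mathsf X\lesssim\mathsf Y$. Conjugation by $e^{\eps_2\sqrt\sigma r}$ changes $P_\sigma$ by $O(\eps_2)$ in these norms. The estimate therefore persists for $\varpi_1=\varpi_0e^{-\eps_2\sqrt\sigma r}$, with a small fixed $\eps_2>0$. By duality there is a linear map $q\mapsto v_1$, independent of $K$, with
$$P_\sigma v_1=q,\qquad\|v_1\|_{X(\varpi_1)}\lesssim\|q\|_{Y(\varpi_1)}\lesssim\|q\|_{Y(\omega)}.$$

For any fixed $C_1$, we have $\omega\approx\varpi_1$ on $\{1/\sigma\le r\le2C_1\sigma^{-1/2}\}$. On $\{r\ge C_1\sigma^{-1/2}\}$, both $r^{-2}$ and $|\nabla\log\omega|^2$ are $O(\sigma/C_1^2)$. Take $C_1$ large, test the equation with $\omega^2(1-\chi(\sqrt\sigma r/C_1))^2\bar v_1$, and add the real and imaginary parts. It follows that the $X(\omega)$ norm of $v_1$ on $\{r\ge1/\sigma\}$ is $O(\|q\|_{Y(\omega)})$. Consequently
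$$q_1=q-P_\sigma\big((1-\chi(\sigma r))v_1\big)$$
is a source supported in $\{r\le2/\sigma\}$, with $\|q_1\|_{Y(\omega)}\lesssim\|q\|_{Y(\omega)}$.

\smallskip
{\bf Step 2.} {\it The region $r\lesssim1/\sigma$.} Lemma~\ref{control}, in the variable $\sigma y$, gives $v_2$ and
$$g_\sigma=\sigma^{-1}e^{i\sigma y_1}\phi_\sigma(\sigma y''),\qquad\phi_\sigma\in\mathcal V,$$
with $-H_0v_2+\cB^0g_\sigma=q_1$ and
\begin{equation}\label{phi}
\sigma^{J+K+s-\gamma-\eta}|\phi_\sigma|\lesssim\|q\|_{Y(\omega_{\sigma,K})}.
\end{equation}
For $r\le2\sigma^{-3/4}$, the rescaled weight of that lemma is comparable to a constant multiple of $(1+\sigma r)^\eta\omega$. Put
$$v_\sigma=(1-\chi(\sigma r))v_1+\chi(\sigma^{3/4}r)v_2.$$
Then $\|v_\sigma\|_{X(\omega)}\lesssim\|q\|_{Y(\omega)}$ and $P_\sigma v_\sigma+\cB g_\sigma=q+\tilde q$. Relative to $\|q\|_{Y(\omega)}$, the term $i\sigma v_2$ contributes $O(\sigma^{-1/2})$ to $\tilde q$, and $A^0-I$ contributes $O(\sigma^{-3/4})$. The commutator and the part of $\cB g_\sigma$ in $\{r\ge\sigma^{-3/4}\}$ contribute $O(\sigma^{-\eta/4})$.

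For large $\Lambda$ we remove $\tilde q$ by a Neumann series in the norm with $K=0$. For any other $K$, the series converges with uniform bounds when $\sigma\ge\sigma_K$, say. For $\sigma\le\sigma_K$ the norms are equivalent to those with $K=0$. So we may assume $\tilde q=0$.

\smallskip
{\bf Step 3.} {\it Summation.} Local elliptic estimates, on balls and half-balls of radius comparable to $1/\mu$, give the bounds for the derivatives of $v_\sigma$. Set $v=\sum v_\sigma e^{i\sigma t}$ and $g(z')=\sum g_\sigma(z')$. Then
$$g(y'+te_1)=\sum_\sigma g_\sigma(y')e^{i\sigma t},$$
so that $P_0v+\cB g=q$. On the support of $g_\sigma$ we have $|y''|\approx1/\sigma$ and $\omega_{\sigma,K}\lesssim r^\eta\sigma^{J+K+s}$. As $\eta+c<m$, the frequency $\sigma$ contributes to $\|r^{c-m-1}\chi_0(\nabla g,g/r)\|_K$ at most
$$C|\phi_\sigma|\sigma^{J+K+s}\Big(\sigma^{2-n}\int_{1/\sigma}^\infty r^{2(\eta+c-m-1)}r\,dr\Big)^{1/2}\lesssim\sigma^{J+K+s-\gamma-\eta-c}|\phi_\sigma|.$$
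The bounds on $g$ now follow from \eqref{phi} and $\gamma+\eta<s$.
\end{proof}

\section{The inner problem}\label{S5}
Let $P_a=\partial_t-\mathcal A-pw_a^{p-1}$ and $I_j=\{t:|t|<3/\Lambda,\ |\log\la(t)+j|<9\}$.

\begin{proposition}\label{inner}
For large $\Lambda$ and each $j$, there is a linear map $q\mapsto(R,G,q')$, defined on sources supported in $\{r\le4\rho_j\}\times\supp(\chi_\Lambda\theta_j)$, such that
$$P_aR=q+G+q'.$$
The function $R$ and the sources $G,q'$ are supported in $\{r\le8\rho_j\}\times I_j$. For all $K\ge0$,
\begin{gather*}
[R]_{j,K}+[\nabla R]_{j,K}\lesssim\la_j^{-C_0}[q]_{j,K},\qquad[q']_{j,K}\lesssim\la_j^{s+3}[q]_{j,K},\\
\|G\|_{K+1}\lesssim\la_j^{-C_0}\Sigma_j^J[q]_{j,K}.
\end{gather*}
\end{proposition}

\begin{proof}
Write $\rho=\rho_j$, $\Sigma=\Sigma_j$ and $H=H_{\la(t)}$. For $i=1,2,3$ let
$$\psi_i(t)=\chi\big(2^{1-i}(\log\la(t)+j)\big)\,\chi(2^{3-i}\Lambda t).$$
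Then $\psi_1q=q$, $\psi_{i+1}=1$ on $\supp\psi_i$, and $\supp\psi_3\subset I_j$. All derivatives of the $\psi_i$ are $O(\la_j^{-\eps})$. Let $\Pi$ be the projection on the frequencies $|\sigma|\le\Sigma$. We treat
$$q^\sharp=\psi_1(1-\Pi)q\quad\hbox{and}\quad q^\flat=\psi_1\Pi q$$
separately and add the results. Below, $\ell$ is a large integer depending only on $n$ and $p$.

\smallskip
{\bf Step 1.} {\it An a priori estimate.} Let $\mathcal O=\{r<16\rho\}\times I_j$, including its part on $\{y_n=0\}$. Let $\varphi\in C_c^\infty(\mathcal O)$ satisfy $\partial_n\varphi=0$ on $\{y_n=0\}$. In Steps 1 and 2, $\|\cdot\|$ is the space-time $L^2$ norm. Lemma~\ref{S} with $b=2-8\kappa$ gives, by duality, $\|\varrho^{-8\kappa}\varphi\|\lesssim\|\varrho^{2-8\kappa}H\varphi\|$. Therefore
$$\|\varphi/\varrho\|\lesssim\la_j^{8\kappa-1}\rho^{2-8\kappa}\|H\varphi\|\le\la_j^{2\kappa}\|H\varphi\|.$$
Since $Q_\la^{p-1}\lesssim\varrho^{-2}$, local elliptic estimates then yield
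\begin{equation}\label{hardy}
\|\varrho\nabla^2\varphi\|+\|\nabla\varphi\|+\|\varphi/\varrho\|\lesssim\la_j^{2\kappa}\|H\varphi\|.
\end{equation}
Integration by parts gives
$$\|(\partial_t+H)\varphi\|^2=\|\varphi_t\|^2+\|H\varphi\|^2-p\iint\partial_t(Q_\la^{p-1})\,\varphi^2.$$
We have $|\partial_t(Q_\la^{p-1})|\lesssim\la_j^{-\eps}\varrho^{-2}$, so the last term can be absorbed by \eqref{hardy}.

Let $P_a^*$ be the adjoint of $P_a$ with respect to the volume of the pulled-back metric. Its boundary condition is again $\partial_n\varphi=0$. Let $\Phi(t)=\ell j(1-\psi_2(t))$. By \eqref{wa},
$$e^{-\Phi}P_a^*e^\Phi=-(\partial_t+H)+O(r)\nabla^2+O(1)\nabla+O(\varrho^{-1-\kappa}+\la_j^{-\eps}).$$
By \eqref{hardy}, the last three terms, applied to $\varphi$, have norm $O(\la_j^\kappa\|H\varphi\|)$. Replacing $\varphi$ by $e^{-\Phi}\varphi$, we conclude that
\begin{equation}\label{apr}
\|e^{-\Phi}\varphi\|+\|e^{-\Phi}\nabla\varphi\|\lesssim\|e^{-\Phi}P_a^*\varphi\|.
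\end{equation}

\smallskip
{\bf Step 2.} {\it High frequencies.} We have $[q^\sharp]_{j,0}\lesssim\la_j^{-\eps}\Sigma^{-K}[q]_{j,K}$, and $\Phi=0$ on the support of $q^\sharp$. By \eqref{apr} and the Riesz representation theorem, there is $\tilde R$, linear in $q$, with
$$P_a\tilde R=q^\sharp\ \hbox{ in }\mathcal O,\qquad\|e^\Phi\tilde R\|\lesssim\|q^\sharp\|.$$
Apply local parabolic regularity on cylinders of radius $\la_j$ and length $\la_j^2$, where the rescaled coefficients are bounded with all their derivatives. It shows that $\tilde R$ and $\nabla\tilde R$ are $O(\la_j^{-C_0}[q^\sharp]_{j,0})$ in the space-time $H^s$ norm on $\{r\le8\rho\}\times\supp\psi_3$. On the cylinders which meet $\supp\psi_3'$, we have $q^\sharp=0$ and $e^{-\Phi}\lesssim\la_j^\ell$. There the bound improves by a factor $\la_j^\ell$.

Take $R=\psi_3\chi(r/(4\rho))\tilde R$ and $q'=\psi_3'\chi(r/(4\rho))\tilde R$, and let $G$ be the spatial commutator, which is supported in $\{r\ge4\rho\}$. The required bounds follow from $[\,\cdot\,]_{j,K}\le\Sigma^K[\,\cdot\,]_{j,0}$ and Lemma~\ref{norms}(iv).

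\smallskip
{\bf Step 3.} {\it Low frequencies.} Let $S=S_{\la(t)}$ with $b=2-8\kappa$. For a source $\tilde q$ and $k\ge0$, put
$$\mathsf n_k(\tilde q)^2=\sum_\sigma\sg^{2(K+s)}(1+\sg/\Sigma)^{2k}\,|\tilde q_\sigma|_{s,b}^2,$$
where the spatial norm is taken with $\la=\la_j$. Multiplication by an operator-valued function of $t$ whose derivatives are all $O(\la_j^{-\eps})$ costs a factor $\la_j^{-\eps}$ in these norms. In particular, $\mathsf n_k(q^\flat)\le C_k\la_j^{-C_0}[q]_{j,K}$ for every $k$.

Write $P_a=-H+P'$, where
$$P'w=\big(w_t-B\cdot\nabla w-p(w_a^{p-1}-Q_\la^{p-1})w,\ -(A-I)\nabla w\big).$$
Let $\mathcal Z=\chi(r/(2\la_j^{1/2}))P'S$. This operator does not enlarge supports in time. On the support of the cut-off, $\varrho^2\Sigma\lesssim\la_j^{2\kappa}$, which controls $w_t$. By \eqref{wa}, the other terms gain $\varrho^{1-\kappa}$. Hence $\mathsf n_k(\mathcal Z\tilde q)\le C_k\la_j^\kappa\,\mathsf n_{k+1}(\tilde q)$ for $\tilde q$ supported in $\supp\psi_1$. The function
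$$W=-S\sum_{i=0}^{\ell-1}\mathcal Z^iq^\flat$$
satisfies $P_aW=q^\flat-\mathcal Z^\ell q^\flat$ for $r<2\la_j^{1/2}$. Take
$$R=\chi(r/\la_j^{1/2})W,\qquad q'=-\chi(r/\la_j^{1/2})\mathcal Z^\ell q^\flat.$$
These satisfy the required bounds if $\ell$ is large.

The source $G$ consists of the commutator and of $-(1-\chi(r/\la_j^{1/2}))q^\flat$. Thus $\mathsf n_k(G)\le C_k\la_j^{-C_0}[q]_{j,K}$ for all $k$. On its support $r\ge\la_j^{1/2}$, so $\mu\le\Sigma+\sg$. It follows that $\|G\|_{K+1}\lesssim\la_j^{-C_0}\Sigma^J\mathsf n_{J+s+1}(G)$.
\end{proof}

\section{Proof of Theorem~\ref{thmN}}\label{S6}

{\bf Step 1.} {\it The fixed point problem.} Let $\alpha=(1-\frac32\kappa)J$. Let $\mathcal X_K$ be the Banach space of families $\mathbf q=(q,(q_j))$, where $q$ is an antiperiodic source and each $q_j$ is supported as in Proposition~\ref{inner}, with norm
$$\|\mathbf q\|_{\mathcal X_K}=\|q\|_K+\sup_j\la_j^{-\alpha}[q_j]_{j,K}.$$
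Let $(v,g)$ and $(R_j,G_j,q_j')$ be given by Propositions~\ref{outer} and~\ref{inner}. Put $R=\sum R_j$, $G=\sum G_j$, $q'=\sum q_j'$ and
$$w=w_a+v+R.$$
Then
\begin{equation}\label{split}
\cN_g(w)=E_0+q+E_1+\sum_jq_j+G+q'+E_2,
\end{equation}
where $E_i=(f_i,F_i)$ and
\begin{align*}
f_1&=-B\cdot\nabla v-(B_g-B)\cdot\nabla(w_a+v)-\big[(w_a+v)^p-w_a^p-c_*r^{-2}v\big],\\
F_1&=-(A-A^0)\nabla v-(A_g-A)\nabla(w_a+v)-\chi_0(e_n\otimes\nabla g+\nabla g\otimes e_n)\nabla Q_0,\\
f_2&=-(B_g-B)\cdot\nabla R-\big[w^p-(w_a+v)^p-pw_a^{p-1}R\big],\\
F_2&=-(A_g-A)\nabla R.
\end{align*}
Let $\zeta_1=\chi(r/\la^{1-\kappa})$, $\zeta_2=\chi(r/\la^{1/2-\kappa})$ and $(\mathcal Ef)(t)=f(t)-f(t+\pi/\Lambda)$. Define $\mathcal T\mathbf q=(\hat q,(\hat q_j))$ by
\begin{align*}
\hat q&=-\mathcal E\Big(\chi_\Lambda\big[(1-\zeta_1)(E_0+E_1)+(1-\zeta_2)(E_2+q')+G\big]\Big),\\
\hat q_j&=-\chi_\Lambda\theta_j\big[\zeta_1(E_0+E_1)+\zeta_2(E_2+q')\big].
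\end{align*}
The $\hat q_j$ have the required supports. By \eqref{split}, a fixed point of $\mathcal T$ solves \eqref{Ng} for $|t|<\tau$ and $y\ne0$.

Let $\mathbb B$ be the closed ball of radius $1/\Lambda$ in $\mathcal X_0$. We claim that, if $J$ and then $\Lambda$ are large,
\begin{equation}\label{claim}
\hbox{$\mathcal T$ is a contraction of $\mathbb B$,\quad and\quad $\mathcal T(\mathbb B\cap\mathcal X_K)\subset\mathcal X_{K+c/2}$ for all $K\ge0$.}
\end{equation}
In Steps 2 and 3, coefficients which are not periodic in time are multiplied by $\chi(\Lambda t)$. This does not affect $\mathcal T$.

\smallskip
{\bf Step 2.} {\it The terms $E_0$ and $E_1$.} We have $\omega_{\sigma,K}\lesssim r^{-2J-s}\sg^{s+K}$. Also $\varrho\lesssim r$ on $\supp(1-\zeta_1)$, and $\varrho\lesssim\la^{1-\kappa}$ on $\supp\zeta_1$. So \eqref{E0} shows that $\mathcal T0$ belongs to every $\mathcal X_K$, and that $\|\mathcal T0\|_{\mathcal X_0}\lesssim\Lambda^{-2}$.

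Expand $(d\,f_1,F_1)$ as a power series in the quantities
\begin{equation}\label{quant}
v/d,\qquad\nabla v,\qquad\Lambda^cr^{c-m-1}\chi_0(\nabla g,\,g/r),
\end{equation}
which are controlled by Proposition~\ref{outer}. By \eqref{slow}, \eqref{Qas} and \eqref{wa}, $1/w_a$ is a multiplier of order $0$, and $w_a^p$ and $\nabla w_a$ have order $-C_0$. The cut-offs $\zeta_1$ and $\theta_j\zeta_1$ have order $-\eps$, uniformly in $j$.

On $\supp(1-\zeta_1)$ we have $\la/r\le\la^\kappa\le r^\kappa$. So $r^m(w_a-Q_0)$ satisfies there the bounds of a multiplier of order $3c$. Now use the cancellation in $F_1$ given by \eqref{Ag}, the bound $A-A^0=O(r|t|)$, and $d\le\min(r,\Lambda^{-1/2})$. They show that the linear part of $\chi_\Lambda(1-\zeta_1)(d\,f_1,F_1)$ is $\Lambda^{-c/2}$ times a combination of the quantities \eqref{quant} with multipliers of order $c$. The higher order terms gain $r^{J-C_0}$, by Lemma~\ref{norms}(ii). Therefore, for $\mathbf q\in\mathbb B$,
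\begin{equation}\label{e1}
\|\chi_\Lambda(1-\zeta_1)E_1\|_{K+c/2}\lesssim\Lambda^{-c/2}\|q\|_K.
\end{equation}
Without using any cancellation, we also get $\|r^{C_0}\chi_\Lambda\theta_j\zeta_1E_1\|_K\lesssim\|q\|_K$. This source is supported where $r\lesssim\la_j^{1-\kappa}$, and there $d\approx r$. By Lemma~\ref{norms}(iii),
\begin{equation}\label{e2}
\la_j^{-\alpha}[\chi_\Lambda\theta_j\zeta_1E_1]_{j,K}\lesssim\la_j^{\kappa J/2-C_0}\|q\|_K.
\end{equation}

\smallskip
{\bf Step 3.} {\it The terms $E_2$, $q'$ and $G$.} Only the indices $i$ with $|i-j|\le10$ contribute on $\supp\theta_j$, and their inner norms are equivalent. The source $\theta_jE_2$ is supported where $r\lesssim\rho_j$. After a cut-off to this region, $v$, $g$ and $\nabla g$ have inner norm $O(\la_j^{J/4-C_0}\|q\|_K)$, by Lemma~\ref{norms}(iii). The functions $R_i$ and $\nabla R_i$ have inner norm $O(\la_j^{\alpha-C_0}\|\mathbf q\|_{\mathcal X_K})$. Every term in the expansion of $E_2$ contains $R$ or $\nabla R$, and at least one more factor among $v,g,\nabla g,R$. Multiplication by $\chi_\Lambda\theta_j\zeta_2$ costs at most $C\la_j^{-s}$. So, for $J$ large and $\zeta\in\{\zeta_2,1-\zeta_2\}$,
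\begin{equation}\label{e3}
\la_j^{-\alpha}[\chi_\Lambda\theta_j\zeta(E_2+q')]_{j,K}\lesssim\la_j^2\|\mathbf q\|_{\mathcal X_K}.
\end{equation}
Since $\Sigma_j^J\la_j^\alpha=\la_j^{\kappa J/2}$, Lemma~\ref{norms}(iv) and Proposition~\ref{inner} give
\begin{equation}\label{e4}
\big\|\chi_\Lambda\big[(1-\zeta_2)(E_2+q')+G\big]\big\|_{K+1}\lesssim\sum_j\la_j^{\kappa J/2-C_0}\,\|\mathbf q\|_{\mathcal X_K}.
\end{equation}

The exponents $C_0$ do not depend on $J$ or $K$. We fix $J$ so large that $\kappa J/2-C_0\ge2$. As $\la_j\lesssim\Lambda^{-1}$, the factors in \eqref{e1}--\eqref{e4} tend to zero as $\Lambda\to\infty$. These estimates come from multilinear bounds on power series, so for $K=0$ they also bound the Lipschitz constant of $\mathcal T$ on $\mathbb B$. This proves the first part of \eqref{claim}. The second part follows from the same estimates and $[\,\cdot\,]_{j,K+1}\le\la_j^{-1}[\,\cdot\,]_{j,K}$.

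\smallskip
{\bf Step 4.} {\it Conclusion.} By \eqref{claim}, $\mathcal T$ has a fixed point in $\mathbb B$, and this fixed point belongs to every $\mathcal X_K$. By Proposition~\ref{outer}, $g$ is smooth, $g(0)=0$ and $\|g\|_{C^J}\lesssim1/\Lambda$. For large $\Lambda$, $\Psi=\Psi_g$ is therefore a diffeomorphism with the stated properties.

Lemma~\ref{norms}(ii) gives $|v|+|\nabla v|\lesssim r^J/\Lambda$ and $|R|+|\nabla R|\lesssim\la^{\alpha-C_0}$. With Lemma~\ref{app}, we obtain
\begin{equation}\label{final}
w\approx\varrho^{-m},\qquad|\nabla w|\lesssim\varrho^{-m-1},\qquad w=Q_{\la(t)}+O(\varrho^{1-\kappa-m}).
\end{equation}
Since $m+2<n$, a cut-off argument shows that \eqref{Ng} also holds across $y=0$. Where $\varrho>0$, the function $w$ is locally bounded, hence smooth. So the corresponding $u$ is a positive classical solution of the Neumann problem in $\Omega$ for $-\tau<t<0$. By \eqref{final}, it stays bounded away from $x_0$ as $t\to0$, and
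$$\|u(\cdot,t)\|_\infty=\la^{-m}+O(1+\la^{1-\kappa-m})=(1+o(1))M(t).$$
We take $T=\tau/2$ and $u_0=u(\cdot,-T)$. Since \eqref{final} holds for all $|t|<\tau$, we have also proved Remark~\ref{remprof}.\qed

\section{Proof of Theorem~\ref{thmD} and Corollary~\ref{cor}}\label{S7}

\begin{proof}[Proof of Theorem~\ref{thmD}]
{\bf Step 1.} {\it The coefficient as a control.} We first keep the Neumann condition. Take $D=\Omega$, $z=x-x_0$, and $X$ compactly supported in $\Omega$ with $X=\partial_{z_1}$ near $x_0$. Set $V=1+\vartheta g$, where $g$ is now a function of $z=(z_1,z'')\in\R\times\R^{n-1}$. Thus
$$\cN_g(w)=w_t-\mathcal Aw-\big(1+(\vartheta g)(y+te_1)\big)w^p.$$
Lemmas~\ref{S}, \ref{app}, \ref{norms} and Proposition~\ref{inner} do not involve $g$. They hold with the same proofs when $\R^n_+$ is replaced by $\R^n$.

In Lemma~\ref{control} we take $\cB^0g=(-gQ_0^p,0)$ and $\phi\in C_c^\infty(\R^{n-1}\setminus\{0\})$. The kernel is now $k_\psi=Q_0^p\psi$. It is a sum of terms $r^{-a}P(y)(\log r)^\iota$ with the same exponents $a$, but now each $P$ is \emph{harmonic}. A nonzero harmonic polynomial is not divisible by $|y|^2$, so $P(i,\mathbf e)$ does not vanish identically for $\mathbf e\in S^{n-2}$. By analyticity, we can choose $\mathbf e$ so that $k=0$ in \eqref{asy} for all the terms. The numbers $l-\nu_l$ are strictly decreasing in $l$ where they are real. Hence the terms have distinct asymptotics, and Lemma~\ref{control} holds for every $p>p_S$.

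In Proposition~\ref{outer} we take $g_\sigma=e^{i\sigma y_1}\phi_\sigma(\sigma y'')$, and $g$ takes the place of $(\nabla g,g/r)$. The measure $\sigma^{2-n}r\,dr$ in Step~3 of its proof becomes $\sigma^{1-n}dr$, with the same result. In Section~\ref{S6}, the terms of $E_1$ and $E_2$ which contain $g$ are replaced by
$$\chi_0gQ_0^p-\vartheta g(w_a+v)^p\quad\hbox{and}\quad-\vartheta g\big[w^p-(w_a+v)^p\big].$$
These satisfy \eqref{e1}--\eqref{e4} for the same reasons as before.

\smallskip
{\bf Step 2.} {\it The Dirichlet condition.} Let $\chi_1,\chi_2:\overline\Omega\to[0,1]$ be smooth and zero near $\supp X\cup\supp\vartheta$, with $\chi_1=1$ near $\partial\Omega$ and $\chi_2=1$ near $\supp\chi_1$. On $\supp\chi_2$ we have $y=x$, $V=1$ and $w=w_a+v$. For $\mathbf q\in\mathbb B$, let $Z$ be zero for $t\le-\tau$ and solve
$$Z_t-\Delta Z=\chi_2\big(|w+Z|^p-w^p\big)\ \hbox{ in }\Omega\times(-\tau,2\tau],\qquad Z=-w\ \hbox{ on }\partial\Omega.$$
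For large $\Lambda$ this solution exists, is uniformly bounded, and is Lipschitz in $v$ for the sup norm. The right-hand side is $O(|Z|)$. By comparison and interior regularity, $Z$ and $\nabla Z$ are $O(e^{-c'\Lambda})$ in space-time $H^s$ near the closure $\mathcal C$ of $\{0<\chi_1<1\}$, for some $c'>0$. The same holds for their Lipschitz constants with respect to $\mathbf q$.

If $w$ is replaced by $\tilde w=w+\chi_1Z$ and the nonlinearity by $|\tilde w|^p$, then \eqref{split} acquires the term
$$E_3=\chi_1\big(|w+Z|^p-w^p\big)-\big(|\tilde w|^p-w^p\big)-2\nabla\chi_1\cdot\nabla Z-Z\Delta\chi_1,$$
which is supported in $\mathcal C$. There $r\gtrsim1$, so $\|\chi_\Lambda E_3\|_K\lesssim\Lambda^{C_0}e^{-c'\Lambda}$ for every $K$. We add $-\mathcal E(\chi_\Lambda E_3)$ to $\hat q$, and \eqref{claim} remains true. The fixed point gives a solution of $u_t-\Delta u=V|u|^p$ for $-\tau<t<0$, which vanishes on $\partial\Omega$ and has smooth positive data at $t=-\tau$. It is positive by the maximum principle. Near $x_0$ it satisfies \eqref{final}, and we conclude as before, with $T=\tau$.
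\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By summing bump functions with small coefficients, we can find $a_0\in C^\infty(\R)$ which is positive on $(-\infty,0)$, zero on $[0,\infty)$, and below any given positive continuous function on $(-\infty,0)$. For (i), take $M=e^{1/a_0}$ with $a_0$ small enough. For (ii), take $M=e^{1/a}$, where $a=0$ on $[0,\infty)$ and
$$a(t)=a_0(t)+e^{1/t}\sin^2(1/t)\quad\hbox{for }t<0,\qquad t_k=-\frac2{(k+1)\pi}.$$
Then $M(t_{2k})\le\exp(e^{1/|t_{2k}|})=:N_k/2$. On the other hand, $M(t_{2k-1})=e^{1/a_0(t_{2k-1})}$ exceeds $2M_k$ if $a_0$ is small enough. Both assertions now follow from \eqref{rate}.
\end{proof}

\end{document}
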